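\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\V}{\mathbb V}

\begin{document}

\title[Removing the closed point]{Removing the closed point from the associated points of integral closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an excellent normal local domain of dimension $d\ge2$ whose residue field is algebraic over a finite field, and let $\cM$ be a submodule of a free $R$-module. We prove that, after passing to a power, the Rees algebra of $\cM$ can be changed along any one prescribed curve so that it acquires deficient analytic spread. The closed point is then associated to none of the integral closures of the powers. As a consequence, every proper ideal that is not primary to the maximal ideal is generated up to radical by $d-1$ elements. This is the Hartshorne--Lichtenbaum theorem with cohomological dimension replaced by arithmetic rank. In particular, every curve in $\Spec(R)$ is a set-theoretic complete intersection, however singular $R$ is. Conversely, these statements fail in every dimension over every other residue field.
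\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be an excellent normal local domain of dimension $d\geq 2$, with maximal ideal $\m$ and residue field $k$. Write $X:=\Spec(R)$ and let $x_0$ be its closed point. Let $\cM$ be a submodule of rank $e\ge 1$ of a free module $\cF$ of finite rank. The Rees algebra $\cR(\cM)$ is the subalgebra of $\mathrm{Sym}(\cF)$ generated by $\cM$. We write $\cM^j\subset\cF^j$ for the components of degree $j$ of these two algebras, and $\overline{\cM^j}$ for the integral closure of $\cM^j$ in $\cF^j$.

For an ideal $I$, theorems of Burch and McAdam say that $x_0\in\Ass_X(R/\overline{I^j})$ for some $j$ if and only if the analytic spread of $I$ equals $d$ (see \cite{McAdam} and \cite[Sct.\ 5.4]{HS}). Rees \cite{Rees} and Katz and Rice \cite{KR} treated submodules of full rank. Rangachev \cite{Rangachev} removed the restriction on the rank. In our setting his theorem and its converse say that $x_0$ lies in none of the sets $\Ass_X(\cF^j/\overline{\cM^j})$ exactly when $\cM$ has \emph{deficient analytic spread}, that is, when the closed fiber of $\Proj(\cR(\cM))$ has codimension at least two. Cutkosky \cite{Cutkosky} recently extended McAdam's theorem to divisorial filtrations.

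These results recognize deficient analytic spread but do not produce it. We ask how much an arbitrary Rees algebra must be changed to become deficient. A change at $x_0$ alone is in general not enough. It would force the saturations of the $\overline{\cM^j}$ to form a finitely generated algebra, which fails already for curves in three-space (cf.\ \cite{Roberts}). The next smallest closed sets are the curves. Our main result says that one curve is enough, and that any curve will do.

\begin{theorem}\label{main}
Assume $k$ is algebraic over a finite field. Let $C\subset X$ be a closed set of dimension one. Then there exist $N\geq1$ and $s_1,\ldots,s_{d+e-2}\in\overline{\cM^N}$ with the following properties. Set $\cA:=R[s_1,\ldots,s_{d+e-2}]$, and let $\overline{\cA_j}$ be the integral closure in $\cF^{Nj}$ of its $j$th component.
\begin{enumerate}
\item[(1)] For every $j$, the modules $\overline{\cA_j}$ and $\overline{\cM^{Nj}}$ are equal on $X\setminus C$.
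\item[(2)] The algebra $\cA$ has deficient analytic spread, and $x_0\notin\Ass_X(\cF^{Nj}/\overline{\cA_j})$ for every $j$.
\end{enumerate}
\end{theorem}

For an ideal $I$ this gives $d-1$ elements that generate a power of $I$, up to integral closure, everywhere off $C$. The Rees valuations of $I$ centered off $C$ are kept, and all those centered at $x_0$ disappear. The ring may have mixed characteristic and need not be Cohen--Macaulay. The curve may lie in its singular locus.

In Sct.\ \ref{applications} we deduce that every proper ideal of such a ring that is not $\m$-primary has arithmetic rank at most $d-1$. The Hartshorne--Lichtenbaum theorem \cite{Hartshorne} gives the weaker conclusion $H^d_I(R)=0$, for any residue field. In particular, every curve in $X$ is a set-theoretic complete intersection, and it supports an ideal whose symbolic Rees algebra is Noetherian. Cowsik and Nori \cite{CN} proved the first of these two statements for power series rings over perfect fields of positive characteristic. Their method projects the curve to a plane, which requires a smooth ambient space. Results for singular ambient spaces, such as that of Mandal and Zinna \cite{MZ}, assume that the curve is already a local complete intersection. For isolated singularities of dimension three we also show that the set of asymptotic prime divisors can be prescribed almost at will.

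The hypothesis on $k$ is restrictive, and we prove no positive result without it. It is, however, the exact range of validity. In Sct.\ \ref{converse} we show that for every other field $k$ and every $d\ge2$ there is a counterexample to Thm.\ \ref{main} with residue field $k$. Normality cannot be dropped either.

For $d=2$ and $e=1$, Thm.\ \ref{main} comes down to the theorem of Artin \cite{Artin} and G\"ohner \cite{Goehner} that the class group of $R$ is torsion. The strategy of cutting down to dimension one and using a torsion Picard group there is due to Moret-Bailly \cite{MB}. Gabber, Liu and Lorenzini \cite{GLL} and Chinburg, Moret-Bailly, Pappas and Taylor \cite{CMPT} used it to construct finite morphisms to projective space, over affine bases all of whose finite covers have torsion Picard group. Our base is the punctured spectrum of $R$. It is not affine, and its Picard group need not be torsion. Common zeros of the sections cannot be avoided in general, and the task is to move them all to one given point.

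The proof is organized as follows. Sct.\ \ref{bertini} contains a Bertini theorem for projective $R$-schemes, modeled on the local theorem of Flenner \cite{Flenner} and Trivedi \cite{Trivedi}. In Sct.\ \ref{surfaces} we combine it with Grothendieck's connectedness theorem to obtain complete intersection surfaces that stay irreducible over the completion of $R$. In Sct.\ \ref{proof} we apply this to a blowup of $\Proj(\cR(\cM))$. The equations of the surface give all but one of the $s_i$. Off its closed fiber, the surface is the punctured spectrum of a two-dimensional normal local ring. So it carries a function vanishing only over the chosen point, and a high power of that function provides the last $s_i$.

\section{Definitions and Conventions}

Except in Sct.\ \ref{converse}, $R$ is as in the introduction and $k$ is algebraic over $\mathbb F_p$. Set $U:=X\setminus\{x_0\}$. For an $X$-scheme $Y$ we write $Y_0$ for the fiber over $x_0$, $Y_U$ for its complement, and $\widehat Y$ for $Y\otimes_R\widehat R$. A \emph{curve} in $X$ is a closed set of dimension one. A graded $R$-algebra $\cA$ has \emph{deficient analytic spread} if $\m\cA$ has height at least two.

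Let $Y$ be integral and projective over $X$. Its closed points lie in $Y_0$, and by the dimension formula the local ring at each of them has dimension $\dim Y$. By excellence, normalizations are finite, and normality and regularity are preserved by the completions that occur below.

We use two known results. An equidimensional scheme of dimension $q$ is \emph{connected in codimension one} if any two of its irreducible components are joined by a chain of components in which consecutive members meet in dimension at least $q-1$.

\begin{theorem}[{Grothendieck \cite[Exp.\ XIII]{SGA2}; see also \cite[Sct.\ 19.2]{BS}}]\label{connected}
Let $B$ be a complete Noetherian local ring, equidimensional of dimension $q$ and connected in codimension one. Let $f_1,\ldots,f_r$ be nonunits with $r\le q-2$. Then any two irreducible components of $\V(f_1,\ldots,f_r)$ are joined by a chain of components in which consecutive members meet in dimension at least $q-r-1$.
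\end{theorem}

\begin{theorem}[Artin \cite{Artin}, G\"ohner \cite{Goehner}]\label{torsion}
Let $B$ be an excellent normal local domain of dimension two whose residue field is algebraic over a finite field. Then the divisor class group of $B$ is torsion.
\end{theorem}

We recall the reason. The class group injects into that of the completion, so assume $B$ is complete, and take a resolution $\widetilde B$ of $\Spec(B)$. The intersection form on the exceptional curves is negative definite. Hence a multiple of any class extends to a line bundle on $\widetilde B$ of degree zero on each of them. Choose an effective exceptional divisor $D$ with $-D$ ample. By Serre vanishing and the theorem on formal functions, $\Pic(\widetilde B)\to\Pic(jD)$ is injective for large $j$. A numerically trivial line bundle on $D_{\mathrm{red}}$ is torsion, since it descends to a finite field. Finally, the kernel of $\Pic(jD)\to\Pic(D_{\mathrm{red}})$ is killed by a power of $p$.

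\section{A Bertini theorem over a local base}\label{bertini}

Let $Y$ be a closed subscheme of $\mathbb P^l_R=\Proj R[T_0,\ldots,T_l]$. Call a form $F$ \emph{good at} $y\in Y$ if its local equation at $y$ is not in the square of the maximal ideal of $\cO_{Y,y}$. If $F$ vanishes and is good at a regular point of $Y$, then $Y\cap\V(F)$ is regular at that point.

\begin{theorem}\label{Bertini}
Given finitely many points of $Y$, there is a form of positive degree over $R$ that vanishes at none of them and is good at every point of $Y$.
\end{theorem}

The first step of the proof follows the Bertini theorem for regular schemes in \cite{BMPSTWW}. The others adapt Flenner's use of differentials.

\begin{proof}
\emph{Step 1: the closed fiber.} After specializing, we may assume that the given points are closed. Since $k$ is perfect, $(Y_0)_{\mathrm{red}}$ is a finite disjoint union of smooth connected locally closed subschemes. We take each given point to be one of these strata. There is a form over $k$ whose zero scheme meets every stratum in a smooth subscheme of codimension one, possibly empty. For infinite $k$ this is the classical Bertini theorem. For finite $k$ it follows from Poonen's theorem \cite[Thm.\ 1.3]{Poonen}, which gives such forms the positive density $\prod_Z\zeta_Z(\dim Z+1)^{-1}$, the product being over the strata.

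Lift this form to a form $F$ over $R$, say of degree $a$. Then $F$ misses the given points and is good at every point of $Y_0$. Both properties persist when we add to $F$ a form of degree $a$ with coefficients in $\m^2$.

\emph{Step 2: strata off the closed fiber.} Since $\widehat Y\to Y$ is surjective, it suffices to make $F$ good at the points of $\widehat Y\setminus Y_0$. Write $\widehat R$ as a quotient of $\Lambda:=W(k)[[x_1,\ldots,x_q]]$, where $W(k)$ is the ring of Witt vectors and the $x_i$ map to generators of $\m$ in $R$.

Let $Z\subset\widehat Y\setminus Y_0$ be an integral locally closed subscheme that lies in a chart $T_\alpha\neq0$, and on which $p$ is either zero or invertible. Take the free $\cO_Z$-module on the $dx_i$ and the $d(T_j/T_\alpha)$ for $j\neq\alpha$. Let $\Omega_Z$ be its quotient by the differentials of the elements of $\Lambda[T/T_\alpha]$ that vanish on $Z$. Formal differentiation induces a derivation $d\colon\cO_Z\to\Omega_Z$.

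The scheme $Z$ lies in affine $l$-space over $k[[x]]$ or over $\Lambda[1/p]$. Both spaces are regular of dimension $q+l$. If $Z$ has codimension $h$ there, its ideal is generically generated by $h$ elements. So the generic rank of $\Omega_Z$ is at least $q+l-h\geq\dim Z$. By Noetherian induction, we can partition $\widehat Y\setminus Y_0$ into finitely many such $Z$ with $\Omega_Z$ locally free of rank at least $\dim Z$.

For a form $G$ of degree $a$ put
$$j_Z(G):=\bigl(G/T_\alpha^a,\ d(G/T_\alpha^a)\bigr)\in H^0(Z,\cO_Z\oplus\Omega_Z).$$
The form $G$ is good wherever $j_Z(G)$ does not vanish. If $w\in R$ does not vanish at $y\in Z$, then the images under $j_Z$ of the forms
\begin{equation}\label{jets}
wT_\alpha^a,\qquad wx_iT_\alpha^a,\qquad wT_jT_\alpha^{a-1}
\end{equation}
generate $\cO_Z\oplus\Omega_Z$ at $y$.

\emph{Step 3: strata of characteristic $p$.} Let $G_1,\ldots,G_r$ be the forms (\ref{jets}) for all $\alpha$ and all $w\in\{x_1^2,\ldots,x_q^2\}$. For each stratum $Z$ of characteristic $p$, consider the subscheme of $Z\times\mathbb A^r$ defined by
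$$j_Z(F)+\lambda_1j_Z(G_1)+\cdots+\lambda_rj_Z(G_r)=0.$$
It is a bundle of affine spaces over $Z$, with fibers of dimension at most $r-1-\dim Z$. So the disjoint union $\Theta$ of these schemes has dimension at most $r-1$.

No generic point of $\Theta$ lies over $x_0$. By prime avoidance some $z\in\m$ vanishes at none of them. The elements $z^p,z^{2p},\ldots$ take pairwise distinct values at each such point, because $1-z^i$ is a unit for $i\ge1$. So for one of them, say $c_1$, the function $\lambda_1-c_1$ vanishes at no generic point of $\Theta$. Replace $\Theta$ by its zero scheme, which has smaller dimension, and repeat with $\lambda_2,\ldots,\lambda_r$. After $r$ steps nothing is left. The $c_i$ are $p$th powers, so $j_Z(c_iG_i)=c_ij_Z(G_i)$. Hence $F+\sum c_iG_i$ is good on all strata of characteristic $p$. Replace $F$ by this form.

\emph{Step 4: strata of characteristic zero.} Argue as in Step 3, with $w=p^2$ and with integers $c_i$. Integers are killed by $d$, and distinct integers take distinct values on these strata. This changes $F$ by a multiple of $p^2$, which does not affect goodness at points of residue characteristic $p$.
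\end{proof}

\section{Irreducible surface sections}\label{surfaces}

\begin{proposition}\label{slice}
Let $Y\subset\mathbb P^l_R$ be a normal integral closed subscheme of dimension $n+1\geq2$. Assume that $H^0(Y,\cO_Y)=R$ and that $\m\cO_Y$ is invertible. Let $D_1,\ldots,D_t$ be prime divisors on $Y$ not contained in $Y_0$. Then there are forms $F_1,\ldots,F_{n-1}$ of positive degree such that $S:=Y\cap\V(F_1,\ldots,F_{n-1})$ has the following properties.
\begin{enumerate}
\item[(1)] $S$ has pure dimension two, is not contained in $Y_0$, and is regular outside a finite set of closed points.
\item[(2)] For each $j$ we have $S\not\subset D_j$ and $S_U\cap D_j\neq\emptyset$.
\item[(3)] $\widehat S$ is irreducible.
\end{enumerate}
\end{proposition}

\begin{proof}
The closed sets $Y$, $Y_0$, $D_j$ and $D_j\cap Y_0$ have pure dimensions $n+1$, $n$, $n$ and $n-1$. The singular locus of $Y$ has dimension at most $n-1$. Choose $F_i$ by applying Thm.\ \ref{Bertini} to $Y\cap\V(F_1,\ldots,F_{i-1})$. Require it to miss the generic points of the intersections of $\V(F_1,\ldots,F_{i-1})$ with each of the closed sets just listed, including the singular locus. Each cut lowers the dimensions of all these intersections. Together with Krull's height theorem, this proves (1) and shows that $S\not\subset D_j$.

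The set $S\cap D_j\cap Y_0$ is finite. It is nonempty, being cut out by $n-1$ forms on a projective $k$-scheme of dimension $n-1$. At any of its points, $S\cap D_j$ has dimension at least one by Krull's theorem. So $S\cap D_j$ is not contained in $Y_0$, which proves (2).

Consider (3). The scheme $\widehat Y$ is normal and $H^0(\widehat Y,\cO)=\widehat R$. So $\widehat Y$ is irreducible and $Y_0$ is connected. This settles the case $n=1$. For $n\ge2$ we apply Thm.\ \ref{connected} three times.

First, let $y$ be a closed point of $Y$. The ring $\widehat{\cO}_{Y,y}$ is a domain of dimension $n+1$, in which $Y_0$ is defined by one equation. So any two components of $Y_0$ through $y$ are joined by a chain of components whose consecutive members meet in dimension at least $n-1$. As $Y_0$ is connected, it is connected in codimension one.

Second, complete the homogeneous coordinate ring of $(Y_0)_{\mathrm{red}}$ at the vertex. The completion of a standard graded domain over $k$ is a domain. So the ring obtained is equidimensional of dimension $n+1$ and connected in codimension one. The components of the zero set of $F_1,\ldots,F_{n-1}$ in it are therefore joined by chains with intersections of dimension at least one. This means that $S_0$ is connected. Every connected component of $\widehat S$ meets $S_0$, so $\widehat S$ is connected.

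Third, suppose $\widehat S$ is reducible. Then two of its components meet at a closed point $y$, and $\widehat{\cO}_{S,y}=\widehat{\cO}_{Y,y}/(F_1,\ldots,F_{n-1})$ has at least two minimal primes. By Thm.\ \ref{connected}, two distinct components of its spectrum meet in dimension at least one. But its punctured spectrum is regular, by (1) and excellence. This is a contradiction.
\end{proof}

\section{The main result}\label{proof}

We first prove a geometric statement, which applies to any normal projective family.

\begin{theorem}\label{geometric}
Let $P$ be a normal integral scheme of dimension $n+1$, projective over $X$, with $H^0(P,\cO_P)=R$. Let $\cL$ be an ample line bundle on $P$, and let $\Sigma$ be a nonempty finite set of closed points of $P_U$. Then there exist $N\ge1$ and $s_1,\ldots,s_n\in H^0(P,\cL^N)$ whose set of common zeros in $P_U$ is exactly $\Sigma$.
\end{theorem}

\begin{proof}
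Note that $P\to X$ is surjective, so $n\geq d-1\geq1$.

\emph{Step 1: the first $n-1$ sections.} Let $\mathcal I$ be the ideal of the closure of $\Sigma$ in $P$. Let $\rho\colon Y\to P$ be the normalized blowup of $\m\mathcal I$. Then $\m\cO_Y$ and $\mathcal I\cO_Y$ are invertible, $\rho_*\cO_Y=\cO_P$, and $\rho$ is an isomorphism over $P_U\setminus\Sigma$. For large $b$ the sheaf $\m\mathcal I\cO_Y\otimes\rho^*\cL^b$ is ample. Use a power of it to embed $Y$ in some $\mathbb P^l_R$.

Choose a nonzero element $z$ in a height one prime of $R$. Since $d\ge2$, it vanishes somewhere on $Y_U$. Let $D_1,\ldots,D_t$ be the components of $\V(z\cO_Y)$ and of $\V(\mathcal I\cO_Y)$ that are not contained in $Y_0$. Take $F_1,\ldots,F_{n-1}$ and $S$ from Prp.\ \ref{slice}. Then $S_U$ is a regular integral scheme of dimension one.

For each $c\in\Sigma$, the fiber $\rho^{-1}(c)$ is a nonempty union of some of the $(D_j)_U$. So by Prp.\ \ref{slice} (2), the set
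$$\Delta:=S_U\cap\rho^{-1}(\Sigma)$$
is finite and maps onto $\Sigma$. Let $Z$ be $\rho(S)$ with its reduced structure. Then $\Sigma\subset Z_U$.

Each $F_i$ is a section of a subsheaf of a positive power of $\rho^*\cL$. So it is the pullback of a section $s_i$ of a positive power of $\cL$. This section vanishes on $\Sigma$, and on $P_U\setminus\Sigma$ it has the same zeros as $F_i$. Hence the set of common zeros of $s_1,\ldots,s_{n-1}$ in $P_U$ is $Z_U$.

\emph{Step 2: $S_U$ is a punctured spectrum.} By Prp.\ \ref{slice} (2), the function $z$ vanishes somewhere on $S_U$ but not identically. So the proper morphism $S_U\to U$ is not constant. Its source is irreducible of dimension one, so it is quasi-finite, and hence finite. Let $\mathfrak p$ be the image of the generic point; then $\dim R/\mathfrak p=2$. Let $B$ be the normalization of $R/\mathfrak p$ in the function field of $S_U$. It is finite over $R$, and $S_U=(\Spec B)_U$.

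The ring $B\otimes_R\widehat R$ is the product of the completions of $B$ at its maximal ideals. Each factor has dimension two, because $R$ is universally catenary. So each factor contributes a nonempty open and closed subset to $\widehat S\setminus S_0$. This scheme is irreducible by Prp.\ \ref{slice} (3). Therefore $B$ is local, and $S_U$ is its punctured spectrum. In particular, $H^0(S_U,\cO)=B$.

By Thm.\ \ref{torsion}, $\Pic(S_U)$ is torsion. So there is a $g\in B$ whose zero set in $S_U$ is exactly $\Delta$. Since $\Delta\neq\emptyset$, the element $g$ is not a unit. There is also an $a\ge1$ such that $\rho^*\cL^a|_{S_U}$ has a nowhere vanishing section $\sigma$. Replacing $a$ by a multiple, we may assume that
\begin{equation}\label{restriction}
H^0(P,\cL^a)\longrightarrow H^0(Z,\cL^a)
\end{equation}
is surjective.

\emph{Step 3: the last section.} The finite morphism $S_U\to Z_U$ is an isomorphism off $\Sigma$. So its conductor is a nonzero ideal of $\cO_{S_U}$ whose zero set lies in $\Delta$. Replace $g$ by a power that lies in the conductor. Then
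$$g\in B':=H^0(Z_U,\cO)\subset B\quad\text{and}\quad g\sigma\in Q:=H^0(Z_U,\cL^a)\subset B\sigma.$$
The ring $B'$ is local and finite over $R$, and $Q$ is a finite $B'$-module.

The cokernel of $H^0(Z,\cL^a)\to Q$ is supported at $x_0$, so it is killed by $\m^r$ for some $r$. As $g$ is a nonunit of $B'$, we have $g^j\in\m^rB'$ for large $j$. Thus
$$g^{j+1}\sigma=g^j\cdot g\sigma\in\m^rQ$$
extends to $Z$. By (\ref{restriction}) it extends to a section $s_n\in H^0(P,\cL^a)$. The zero set of $s_n$ in $Z_U$ is $\rho(\Delta)=\Sigma$. It remains to replace $s_1,\ldots,s_n$ by powers that have a common degree $N$.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{main}]
Set $\cR^\dagger:=\bigoplus_j\overline{\cM^j}$. The ring $\mathrm{Sym}(\cF)$ is normal, and its fraction field is purely transcendental over that of $\cR(\cM)$. So $\cR^\dagger$ is the normalization of $\cR(\cM)$, and it is finite over $\cR(\cM)$. The scheme $P:=\Proj(\cR^\dagger)$ is normal and integral of dimension $d+e-1$. Let $\cL$ be the pullback to $P$ of $\cO(1)$ on $\Proj(\cR(\cM))$. It is ample.

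We have $H^0(P,\cL^j)=\overline{\cM^j}$ for all $j\geq0$. Indeed, multiplication by a section of $\cL^j$ carries the ideal $\cR^\dagger_{\geq i}$ into itself for large $i$. So the section is integral over $\cR^\dagger$ by the determinantal trick. In particular, $H^0(P,\cO_P)=R$.

Choose a nonempty finite set $\Sigma$ of closed points of $P_U$ lying over $C$. Thm.\ \ref{geometric} provides $s_1,\ldots,s_{d+e-2}\in\overline{\cM^N}$ that have no common zero on $P$ over $X\setminus C$. So at each point of $X\setminus C$, the localization of $\cR^\dagger$ is finite over that of $\cA$. This proves (1).

Set $\cA^\dagger:=\bigoplus_j\overline{\cA_j}$. It is the integral closure of $\cA$ in the normal domain $\bigoplus_j\overline{\cM^{Nj}}$, whose fraction field is finite over that of $\cA$ by what we just proved. So $\cA^\dagger$ is normal and finite over $\cA$. Both are catenary graded domains whose homogeneous maximal ideals have height $d+e$. Counting generators gives
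$$\dim\cA^\dagger/\m\cA^\dagger=\dim\cA/\m\cA\leq d+e-2.$$
Hence $\m\cA$ and $\m\cA^\dagger$ have height at least two.

Suppose $b\in\cF^{Nj}$ and $\m b\subset\overline{\cA_j}$. Then $b$ lies in the localization of $\cA^\dagger$ at every prime of height one. By normality, $b\in\overline{\cA_j}$. This proves (2).
\end{proof}

\section{Arithmetic rank and asymptotic prime divisors}\label{applications}

For an ideal $J$ write $\overline{A}^*(J):=\bigcup_{j\ge1}\Ass_X(R/\overline{J^j})$.

\begin{theorem}\label{ara}
For a proper ideal $I$ of $R$ the following are equivalent:
\begin{enumerate}
\item[(1)] $I$ is not $\m$-primary;
\item[(2)] $I$ has the same radical as an ideal generated by $d-1$ elements;
\item[(3)] $I$ has the same radical as an ideal $J$ with $x_0\notin\overline{A}^*(J)$.
\end{enumerate}
When these conditions hold, one ideal serves for both {\rm(2)} and {\rm(3)}.
\end{theorem}

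\begin{proof}
An $\m$-primary ideal violates (3), and it violates (2) by Krull's height theorem. Assume (1). We may assume $I\neq0$. Choose a curve $C\subset\V(I)$ and apply Thm.\ \ref{main} with $\cM=I$ and $\cF=R$. Let $J:=(s_1,\ldots,s_{d-1})$. Then $J\subset\overline{I^N}$, and $\overline J=\overline{I^N}$ off $C$. So $\V(J)=\V(I)$. By Thm.\ \ref{main} (2), $x_0\notin\overline{A}^*(J)$.
\end{proof}

\begin{corollary}\label{curves}
Every curve in $X$ is a set-theoretic complete intersection. Every prime $\mathfrak q$ with $\dim R/\mathfrak q=1$ has a $\mathfrak q$-primary ideal whose symbolic Rees algebra is Noetherian.
\end{corollary}

\begin{proof}
The first statement is part of Thm.\ \ref{ara}. For the second, take $J$ as in that theorem for $I=\mathfrak q$. Each $\overline{J^j}$ is $\mathfrak q$-primary, so it contains $J^{(j)}:=J^jR_{\mathfrak q}\cap R$. Thus $\bigoplus_jJ^{(j)}$ lies between $\cR(J)$ and its normalization, and it is finite over $\cR(J)$. It is the symbolic Rees algebra of $J^{(1)}$.
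\end{proof}

The next corollary uses the control off $C$, and not just the radical.

\begin{corollary}\label{prescribe}
Assume $d=3$ and $U$ is regular. Let $\Phi$ be a finite set of nonzero primes of $R$, at least one of which has height two. Then $\Phi=\overline{A}^*(J)$ for some ideal $J$. If $x_0\notin\Phi$, then $J$ can be generated by two elements.
\end{corollary}

\begin{proof}
Let $I$ be the intersection of the height one primes in $\Phi$, with $I=R$ if there are none. It is invertible on $U$, so its normalized blowup $P$ satisfies $P_U=U$. Run the proof of Thm.\ \ref{main} with $\Sigma$ the set of height two primes in $\Phi$. We get $J=(s_1,s_2)$ with $x_0\notin\overline{A}^*(J)$ and $J\cO_U=I^N\mathfrak b$, where $\mathfrak b$ is an ideal sheaf with zero set $\Sigma$.

The height one primes in $\overline{A}^*(J)$ are those containing $I$. At a prime $\mathfrak q$ of height two we have $\overline{J^j}R_{\mathfrak q}=h^j\,\overline{\mathfrak b_{\mathfrak q}^j}$, where $h$ generates $I^NR_{\mathfrak q}$. So $\mathfrak q$ is associated to $\overline{J^j}$ if and only if $\mathfrak q\in\Sigma$. Hence $\overline{A}^*(J)=\Phi\setminus\{x_0\}$.

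If $x_0\in\Phi$, replace $J$ by $\m J$. Nothing changes on $U$. The closed fiber of the blowup of $\m J$ is a divisor, so $\m J$ has analytic spread three, and $x_0\in\overline{A}^*(\m J)$.
\end{proof}

\section{A converse to the main result}\label{converse}

\begin{theorem}\label{sharp}
Let $k$ be a field that is not algebraic over a finite field, and let $d\geq2$. There is a normal local domain $R$ of dimension $d$, essentially of finite type over its residue field $k$, with a curve $C$ that is not a set-theoretic complete intersection. Moreover, $x_0\in\overline{A}^*(J)$ for every ideal $J$ with $\V(J)=C$.
\end{theorem}

So in each dimension, both Thm.\ \ref{main} and Thm.\ \ref{ara} characterize the algebraic extensions of finite fields. For $d=2$ the example below is the classical cone over an elliptic curve.

\begin{proof}
The field $k$ contains $\mathbb Q$ or $\mathbb F_p(t)$. So there is a Weierstrass cubic $E\subset\mathbb P^2_k$ with a rational point $c$ of infinite order. Let $A$ be the homogeneous coordinate ring of $E$. Let $R$ be the localization of $A[x_1,\ldots,x_{d-2}]$ at its homogeneous maximal ideal, and set $\Lambda:=R/A_+R$. Let $C$ be the line over $c$ in the cone $x_1=\cdots=x_{d-2}=0$.

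Let $Y\to X$ be the blowup of $A_+R$. The scheme $Y$ is regular, its exceptional divisor is $D=E\times_k\Spec(\Lambda)$, and its closed fiber is $E$. We have $\cO(-D)|_E=\cO_E(1)$. The strict transform $C'$ of $C$ meets $D$ transversally at $c$.

For a coherent sheaf $\mathcal G$ supported on $C'\cup E$, the kernel and cokernel of $\mathcal G(-D)\to\mathcal G$ are supported on $E$. By d\'evissage they have classes in $K_0(E)$. Let $\theta(\mathcal G)$ be the class of the cokernel minus the class of the kernel. The function $\theta$ is additive on short exact sequences and vanishes on sheaves of finite length. Also, $\theta(\cO_{C'})=[\cO_c]$, and $\theta(\mathcal N)=[\mathcal N]-[\mathcal N(1)]$ for a line bundle $\mathcal N$ on $E$.

Suppose $C=\V(f_1,\ldots,f_{d-1})$. The zero scheme $Z$ of the $f_i$ on $Y$ is supported on $C'\cup E$. Let $a\geq1$ and $b$ be its multiplicities along $C'$ and $E$. Then
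$$\det\theta(\cO_Z)=\cO_E(ac)\otimes\cO_E(-b).$$
On the other hand, $Z$ has codimension $d-1$ in the regular scheme $Y$, so the Koszul complex of the $f_i$ resolves $\cO_Z$. Therefore
$$\theta(\cO_Z)=\sum_i(-1)^i[H_i(f;\cO_D)]=\Bigl(\sum_i(-1)^i\,\mathrm{length}\,H_i(f;\Lambda)\Bigr)[\cO_E].$$
The $d-1$ elements $f_i$ generate an ideal of finite colength in $\Lambda$, which has dimension $d-2$. So this Euler characteristic is zero. Hence $\cO_E(ac)\simeq\cO_E(b)$, and $c$ has finite order, a contradiction.

Finally, suppose $\V(J)=C$ and $x_0\notin\overline{A}^*(J)$. Then $J$ has analytic spread at most $d-1$. As $k$ is infinite, $J$ has a reduction generated by $d-1$ elements, which we have just excluded.
\end{proof}

The Hartshorne--Lichtenbaum theorem holds for all complete local domains. Its counterpart Thm.\ \ref{ara} does not, even over a finite field.

\begin{proposition}
For every field $k$ and every $d\geq2$, there is a complete local domain of dimension $d$ with residue field $k$ that contains a curve which is not a set-theoretic complete intersection.
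\end{proposition}

\begin{proof}
Let $V:=k[[u,v,x_1,\ldots,x_{d-2}]]$, and let $R$ consist of the $g\in V$ with $g(t,0,x)=g(0,t,x)$. Then $R$ contains $k[[u+v,uv,x]]$, over which $V$ is finite. So $R$ is a complete local domain of dimension $d$. Let $C':=\V(v-u^2,x_1,\ldots,x_{d-2})\subset\Spec(V)$, and let $C$ be its image in $\Spec(R)$. Since $uvV\subset R$, the preimage of $C$ is $C'$.

Suppose $f_1,\ldots,f_{d-1}\in R$ cut out $C$. Then $V/(f)$ is Cohen--Macaulay of dimension one and is supported on $C'$, say with multiplicity $a\ge1$. The functions $u$ and $v$ have orders one and two on $C'$. So $V/(f,u)$ has length $a$, and $V/(f,v)$ has length $2a$. But these two rings are isomorphic by the definition of $R$.
\end{proof}

\end{document}
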